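# Bezrukavnikov's equivalence for integral motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group with connected center. We prove that Iwahori-equivariant stratified Tate motives on the affine flag variety of $G$, over $\operatorname{Spec}\mathbf Z$ and with integral coefficients, are monoidally equivalent to coherent sheaves on a motivic form of the Steinberg stack of the dual group. This form is built from the formal dual group and its power maps. The proof rests on a rigidity theorem for monodromic affine Hecke categories. Exponential motives on the flag variety supply the normalization needed to apply it.

**Contents.** 1. Introduction. 2. Complete Tate motives. 3. Hecke data. 4. The motivic Steinberg stack. 5. Monodromic motives on the affine flag variety. 6. The equivalence.

## 1. Introduction

Kazhdan–Lusztig [KL] and Ginzburg realized the affine Hecke algebra as the equivariant K-theory of the Steinberg variety of the dual group. Bezrukavnikov [Be] lifted this to a monoidal equivalence for $\overline{\mathbf Q}_\ell$-sheaves. Cass, van den Hove and Scholbach have proposed to prove it for integral motives, which would give a tamely ramified local Langlands correspondence that retains weights and is independent of $\ell$. To this end they constructed the Satake equivalence [CHS1], the central functor [CHS2] and the Casselman–Shalika equivalence [CHS3], and they announce the Arkhipov–Bezrukavnikov equivalence as the next step.

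In this paper we prove the motivic version of Bezrukavnikov's equivalence for groups with connected center.

### 1.1. A motivic Bezrukavnikov equivalence

Let $G$ be a split reductive group over $\mathbf Z$, with Iwahori subgroup $\mathcal I$ and affine flag variety $\mathrm{Fl}$. Let $\mathrm{DTM}(\mathcal I\backslash \mathrm{Fl})^{\mathrm{lc}}$ be the convolution category of equivariant stratified Tate motives with $\mathbf Z$-coefficients whose underlying motive is compact. A subscript $\mathrm r$ denotes the reduced motives of [ES].

On the dual side, consider the graded derived Steinberg stack over $\mathbf Z$,
$$\mathrm{St}=\big(\hat{\mathfrak n}/\hat B\times_{\hat{\mathfrak g}/\hat G}\hat{\mathfrak n}/\hat B\big)/\mathbf G_m .$$
For a smooth affine group $H$, the maps $h\mapsto h^k$ turn the completed coordinate ring at the identity into a pro-Tate motive $\mathcal O(H^{\mathrm{mot}})$, with associated graded $\mathcal O(\operatorname{Lie}H)$. Replacing $\hat{\mathfrak n}$ and $\hat{\mathfrak g}$ by $\hat U^{\mathrm{mot}}$ and $\hat G^{\mathrm{mot}}$ gives a convolution category $\mathrm{Coh}(\mathrm{St}^{\mathrm{mot}})$; see Definition 4.2.

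**Theorem 1.1.** *Suppose that $G$ has connected center. There is a commutative diagram of monoidal functors*
$$\begin{array}{ccc}
\mathrm{DTM}(\mathcal I\backslash \mathrm{Fl})^{\mathrm{lc}}&\xrightarrow{\ \cong\ }&\mathrm{Coh}(\mathrm{St}^{\mathrm{mot}})\\
\downarrow&&\downarrow\\
\mathrm{DTM}_{\mathrm r}(\mathcal I\backslash \mathrm{Fl})^{\mathrm{lc}}&\xrightarrow{\ \cong\ }&\mathrm{Coh}(\mathrm{St}),
\end{array}$$
*whose rows are equivalences of $\infty$-categories and whose columns are reduction functors. The upper row is linear over compact Tate motives on $\operatorname{Spec}\mathbf Z$. For dominant $\lambda$, it sends the costandard motive $\nabla_\lambda$ to $\mathcal O(\lambda)$ on the diagonal.*

No prime is inverted. The hypothesis on the center is the one made in [KL], and it covers $\mathrm{GL}_n$ and all adjoint groups. We do not treat disconnected centers or non-unipotent monodromy.

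The closest earlier results are those of Bezrukavnikov–Riche [BR2], for modular coefficients away from some small primes, and of Dhillon–Taylor [DT], for Betti sheaves with integral coefficients. Both concern sheaves without weights or Galois action. The lower row above is an integral form of the mixed equivalence anticipated in [Be, §11.1].

The upper row has a feature that does not appear on the affine Grassmannian. In [CHS3], the motivic category is obtained from the reduced one by extending scalars. Here the structure sheaf of the spectral side already involves non-split extensions of Tate motives (Toy Example 2.6).

### 1.2. Rigidity of Hecke data

The proof uses neither nearby cycles, nor the Satake equivalence, nor Bezrukavnikov's theorem. Instead we characterize the monodromic affine Hecke category. A *Hecke datum* (Definition 3.1) is essentially a monoidal category with invertible objects satisfying Bernstein's relations, a quadratic relation, and $\underline{\mathrm{Hom}}(1,\nabla_w)=0$ for $w\ne1$. The relations are only required up to unspecified isomorphism.

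**Theorem 1.2.** *If $G$ has connected center and simply connected derived group, any two Hecke data generate equivalent monoidal categories.*

This is Theorem 3.2. We first identify the two categories away from the root hyperplanes, by a topological argument in the spirit of [EW]. We then show that this identification preserves morphisms between tilting objects, using a variant of Libedinsky's light leaves [Li]. The strategy of comparing tilting objects goes back to Soergel, and appears in related settings in [BY, Do, BR2].

### 1.3. The two Hecke data

The spectral datum (§4) lifts the braid group kernels of Bezrukavnikov–Riche [BR1] to motives. Its axioms follow from a weight estimate on Bott–Samelson varieties. Eberhardt [Eb] uses the same cells and a related estimate for the finite Hecke category in characteristic zero.

On the automorphic side (§5), the geometric costandard objects have to be twisted by certain invertible motives, which play the role of Gauss sums. We avoid computing these by letting the objects act on the exponential motives of [CHS3]. This is a motivic form of the Whittaker rigidification of Lusztig–Yun [LY].

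## 2. Complete Tate motives

In this section we set up a category of coefficients on which reduction is conservative, and construct the algebras $\mathcal O(H^{\mathrm{mot}})$.

### 2.1. Preliminaries and recollections

Let $\mathcal C=\mathrm{DTM}(\operatorname{Spec}\mathbf Z)$. Let $\mathcal C_{\mathrm r}$ be the derived category of graded abelian groups, with grading shift $\langle n\rangle$. We use the following known facts.

- **(M1)** The complex $R\Gamma(\operatorname{Spec}\mathbf Z,\mathbf Z(n))$ is perfect over $\mathbf Z$. It is zero for $n<0$, equals $\mathbf Z$ for $n=0$, and lies in degrees $\ge1$ for $n>0$. This combines theorems of Quillen, Borel and Rost–Voevodsky; see [Ka, Sp].
- **(M2)** For $n\ge0$, the map $H^i(\operatorname{Spec}\mathbf Z,\mathbf Q/\mathbf Z(n))\to H^i(\mathrm{Gal}_{\mathbf Q},\mathbf Q/\mathbf Z(n))$ is bijective for $i\le0$ and injective for $i=1$. This is the Beilinson–Lichtenbaum theorem [Vo] for $\mathbf Q$ together with localization.
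- **(M3)** There is a symmetric monoidal functor $\mathcal C_{\mathrm r}\to\mathcal C$, $\mathbf Z\langle n\rangle\mapsto\mathbf Z(n)$, split by reduction [Sp, ES].

**Definition 2.1.** Let $\widehat{\mathcal C}$ be the category of complete decreasingly filtered objects of $\mathcal C$ whose $n$-th graded piece lies in $\mathrm D(\mathbf Z)\otimes\mathbf Z(n)$, with the completed tensor product. The graded pieces define a functor $\mathrm{gr}\colon\widehat{\mathcal C}\to\mathcal C_{\mathrm r}$. An object $M$ is *flat* if $\mathrm{gr}\,M$ is torsion free and lies in cohomological degree $0$.

**Lemma 2.2.**

1. *The functor $\mathrm{gr}$ is conservative. It commutes with limits, colimits, tensor products and internal Homs.*
2. *The slice filtration $\mathcal C\to\widehat{\mathcal C}$ is symmetric monoidal. It identifies compact motives with the objects $M$ for which $\bigoplus_n\mathrm{gr}_nM$ is perfect.*
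3. *Mapping spaces between flat objects are discrete, and $\mathrm{gr}$ is faithful on flat objects.*

*Proof.* By (M1), the subcategories $\mathrm D(\mathbf Z)\otimes \mathbf Z(n)\subset\mathcal C$ are closed under limits, and internal Homs between two of them lie in a third. So (1) follows from the same statement for all complete filtered objects. Part (2) holds because $\mathrm{Map}(\mathbf Z(a),\mathbf Z(b))=0$ for $a>b$.

For (3), the mapping spectrum from $M$ to $N$ is the limit of a tower with layers
$$\prod_kR\mathrm{Hom}_{\mathbf Z}\big(\mathrm{gr}_kM,\ \mathrm{gr}_{k+n}N\otimes R\Gamma(\mathbf Z(n))\big),\qquad n\ge0 .$$
These lie in degrees $\ge0$, and in degrees $\ge1$ if $n>0$. ∎

**Convention 2.3.** A presentable $\widehat{\mathcal C}$-linear category $\mathcal A$ has mapping objects $\underline{\mathrm{Hom}}\in\widehat{\mathcal C}$. An object $M$ is *atomic* if $\underline{\mathrm{Hom}}(M,-)$ is linear and preserves colimits. All our categories are generated by atomic objects, so they are categories of enriched presheaves [Hi]. The functor
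$$\mathrm{gr}\colon\mathcal A\to\mathrm{gr}\,\mathcal A:=\mathcal A\otimes_{\widehat{\mathcal C}}\mathcal C_{\mathrm r}$$
is then computed pointwise. By Lemma 2.2 it is conservative and commutes with $\underline{\mathrm{Hom}}$.

### 2.2. Formal groups as motives

An *Adams lattice* is a lattice $M$ in a finite-dimensional graded $\mathbf Q$-vector space $V$ such that every $M\otimes\mathbf Z_\ell$ is stable under $\mathbf Z_\ell^\times$, acting on $V_n$ by the $n$-th power.

**Lemma 2.4.** *Adams lattices are equivalent, as a symmetric monoidal category, to compact flat motives whose rationalization is a sum of Tate twists. The motive of $M\subset V$ has rationalization $\bigoplus V_n(n)$ and $\ell$-adic realization $M\otimes\mathbf Z_\ell$, with Galois action through the cyclotomic character.*

*Proof.* Let $N$ be compact and flat. By (M1), (M2) and the five lemma, $H^0(N\otimes\mathbf Q/\mathbf Z)$ injects into the Galois invariants of its étale realization. It equals them if $\mathrm{gr}_nN=0$ for $n<0$. Taking for $N$ an internal Hom shows that maps of flat motives are the rational maps preserving all $\ell$-adic lattices.

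It remains to realize a given $M$. Let $a$ be minimal with $V_a\neq0$. The lattice $M'=M\cap V_{>a}$ is realized by induction. The lattice $M$ is determined by a Galois-equivariant map $M/M'\to M'\otimes\mathbf Q/\mathbf Z$, which by the above comes from a map of motives. The fiber product of this map with $M'\otimes\mathbf Q$ is the required motive. ∎

Let $H$ be a smooth affine group over $\mathbf Z$, with augmentation ideal $\mathfrak m$. The exponential map grades $\mathcal O(H)/\mathfrak m^n\otimes\mathbf Q$, and $h\mapsto h^k$ acts in degree $j$ by $k^j$. These maps are defined over $\mathbf Z$, which is dense in $\mathbf Z_\ell$. Hence $\mathcal O(H)/\mathfrak m^n$ is an Adams lattice.

**Definition 2.5.** We put $\mathcal O(H^{\mathrm{mot}})=\lim_n\mathcal O(H)/\mathfrak m^n$. This is a flat commutative algebra in $\widehat{\mathcal C}$, functorial in $H$, with associated graded $\mathrm{Sym}(\mathfrak h^*\langle1\rangle)$.

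**Toy Example 2.6.** For $H=\mathbf G_m$ we obtain $\mathbf Z[[e^x-1]]\subset\mathbf Q[[x]]$. The subquotient $\mathfrak m/\mathfrak m^3$ is spanned by $x+x^2/2$ and $x^2$. It is not a graded lattice, so it is a non-split extension of $\mathbf Z(1)$ by $\mathbf Z(2)$.

## 3. Hecke data

In this section we show that a short list of relations determines the monodromic affine Hecke category.

### 3.1. Definitions

Let $\Lambda=X_*(T)=X^*(\hat T)$, let $\Phi\subset\Lambda$ be the roots of $\hat G$, and let $W=\Lambda\rtimes W_0=W_{\mathrm{af}}\rtimes\Omega$. Since $G$ has connected center, every root $\alpha$ admits a $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=1$.

The extended affine braid group $\mathrm{Br}$ has generators $\theta_\lambda$ and $\sigma_s$, for $s\in W_0$ simple with root $\alpha=\alpha_s$. The relations are the braid relations, $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$, and
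$$\sigma_s\theta_\lambda=\theta_\lambda\sigma_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad \sigma_s\theta_{s\lambda}\sigma_s=\theta_\lambda\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1 .$$
It is the orbifold fundamental group of the complement of the affine root hyperplanes in $\Lambda\otimes\mathbf C$, modulo $W$; see [vdL] and [BR1, §1.1]. Let $\sigma_w$ be the positive lift of $w\in W$, so that $\theta_\lambda=\sigma_\lambda$ for dominant $\lambda$.

Put $R=\mathcal O(\hat T^{\mathrm{mot}})$ and $S=\mathrm{gr}\,R=\mathrm{Sym}(\Lambda\langle1\rangle)$. A *line* is an $R$-module whose associated graded is some $S\langle n\rangle$. Lines are invertible.

*In the rest of §3, and in §4.4 and §5.2, we assume that the derived group of $G$ is simply connected.* Then every $\alpha\in\Phi$ is primitive in $\Lambda$. The kernel $I_\alpha$ of $R\to\mathcal O((\ker\alpha)^{\mathrm{mot}})$ is a line with associated graded $\alpha S$. Put
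$$K=\operatorname{colim}_n\Big(\prod_{\alpha>0}I_\alpha\Big)^{-n},\qquad \mathrm{gr}\,K=S[1/d],\qquad d=\prod_{\alpha>0}\alpha .$$
By Gauss's lemma, $K/R$ is flat. The word *generic* refers to tensoring mapping objects with $K$.

If $\mathcal H$ is monoidal with $\underline{\mathrm{End}}(1)=R$, there is a monoidal functor $\mathrm{Mod}_R\to\mathcal H$. We use it to regard $R$-modules as objects of $\mathcal H$, and we write products by juxtaposition.

**Definition 3.1.** A *Hecke datum* is a monoidal $\widehat{\mathcal C}$-linear category $\mathcal H$ with $\underline{\mathrm{End}}(1)=R$, together with invertible objects $\nabla_s$ and $J_\lambda$ satisfying (H1)–(H5).

- **(H1)** Conjugation by $\nabla_s$ acts on $R$ as $s$, and conjugation by $J_\lambda$ acts trivially.
- **(H2)** The $\nabla_s$ satisfy the braid relations up to isomorphism, $J_\lambda J_\mu\cong J_{\lambda+\mu}$, and
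$$\nabla_sJ_\lambda\cong J_\lambda\nabla_s\ \text{ if }\langle\lambda,\alpha^\vee\rangle=0,\qquad \nabla_sJ_{s\lambda}\nabla_s\cong I_\alpha J_\lambda(1)\ \text{ if }\langle\lambda,\alpha^\vee\rangle=1 .$$
- **(H3)** With $\Delta_s=I_\alpha\nabla_s^{-1}$, there is a cofiber sequence $\Delta_s\xrightarrow{c}\nabla_s\xrightarrow{\varepsilon}R/I_\alpha$.

By (H2), each $\sigma_w$ defines an invertible object $\nabla_w$, up to a line.

- **(H4)** $\underline{\mathrm{Hom}}(1,\nabla_w)=0$ for $w\ne1$.
- **(H5)** In $\mathrm{gr}\,\mathcal H$, rationally and ignoring the grading, the isomorphisms $\nabla_\omega\nabla_{\omega'}\cong\nabla_{\omega\omega'}$ for $\omega,\omega'\in\Omega$ can be chosen associative.

Let $\mathcal H^c\subset\mathcal H$ consist of the objects whose associated graded lies in the thick subcategory generated by the $\mathrm{gr}\,\nabla_w\langle n\rangle$.

**Theorem 3.2.** *For any two Hecke data there is a $\widehat{\mathcal C}$-enriched monoidal equivalence $\mathcal H^c\cong\mathcal H'^c$ which is the identity on $R$ and matches the objects $\nabla_s$ and $J_\lambda$.*

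We first record the lines that appear in relations. Let $\mathbb F$ be the free group on symbols $\sigma_s,\theta_\lambda,I_\alpha$, and let $F(g)\in\mathcal H$ be the invertible object defined by $g\in\mathbb F$. Let $N_1\subset N$ be the kernels of the maps from $\mathbb F$ to $\mathrm{Br}$ and to $W$. Let $\mathbb M$ be the free abelian group on $R(1)$ and the $I_\alpha$ for $\alpha>0$. The group $W$ permutes this basis.

The homomorphism $\mathbb F\to(\mathbb M\otimes\mathbf Q)\rtimes\mathrm{Br}$ given by
$$\sigma_s\mapsto\sigma_s,\qquad I_\alpha\mapsto I_\alpha,\qquad\theta_\lambda\mapsto\prod_{\beta>0}I_\beta(1)^{-\langle\lambda,\beta^\vee\rangle/2}\cdot\theta_\lambda$$
respects the formulas in (H2). It therefore restricts to a homomorphism $m\colon N_1\to\mathbb M$, independent of the datum, with $F(n)\cong m(n)$.

Suppose that $g\sigma_sg^{-1}=\sigma_t$ in $\mathrm{Br}$. Then $m(g\sigma_sg^{-1}\sigma_t^{-1})=a\cdot t(a)^{-1}$ for some $a\in\mathbb M\otimes\mathbf Q$. As $t$ permutes a basis, we may take $a\in\mathbb M$. So, after multiplying $g$ by a word in the $I_\alpha$, we have in every datum
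$$F(g)\nabla_sF(g)^{-1}\cong\nabla_t. \tag{3.1}$$

Every affine root hyperplane is $W$-conjugate to a simple one through the origin. Hence $\sigma_s$ is conjugate to a finite generator for every simple affine reflection $s$. We fix conjugating elements in $\mathbb F$ and use them to define $\nabla_s,\Delta_s,c,\varepsilon$ for all such $s$. We also fix lifts to $\mathbb F$ of the elements of $\Omega$.

### 3.2. Tilting objects

Put $\Xi_s=\nabla_s\times_{R/I_\alpha}1$. There are cofiber sequences
$$\Delta_s\to\Xi_s\to1,\qquad I_\alpha\to\Xi_s\to\nabla_s\xrightarrow{\eta_s}I_\alpha[1].$$
Generically $\Xi_s=1\oplus\nabla_s$. A *tilting word* is a product of objects $\Xi_s$ and $\nabla_\omega$.

In the next lemma we work in $\mathrm{gr}\,\mathcal H$ and drop $s$ from the notation.

**Lemma 3.3.**

1. *The group of maps $\nabla\to S/\alpha$ is $\mathbf Z\varepsilon$.*
2. *There is a unique isomorphism $\varphi\colon\nabla\Xi\to\Xi$ over $\nabla$. Its other generic component is $\kappa=\pm\alpha\,(\nabla c)^{-1}\colon\nabla\nabla\to1$.*
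3. *There is a map $\mu\colon\Xi\to\Xi\Xi$ whose projections to $1\cdot\Xi$ and $\nabla\Xi$ are $\mathrm{id}$ and $\varphi^{-1}$. The composite $1\langle1\rangle\to\Xi\to\Xi\Xi$ exhibits $\Xi\langle-1\rangle$ as dual to $\Xi$.*

*Proof.* By (H4), $\underline{\mathrm{Hom}}(1,\nabla)$ and $\underline{\mathrm{Hom}}(\Delta,1)$ vanish. Together with (H3), this gives (1). It also shows that the degree zero parts of $\mathrm{Ext}^1(1,\Delta)$ and $\mathrm{Ext}^1(\nabla,1\langle1\rangle)$ are infinite cyclic, generated by the classes of $\Xi$. Moreover $\underline{\mathrm{Hom}}(\Xi,1)$ and $\underline{\mathrm{Hom}}(\Xi,\nabla)$ are free on the projections. Thus $\underline{\mathrm{End}}(\Xi)\cong S\oplus S\langle1\rangle$.

Multiplying $\Delta\to\Xi\to1$ by $\nabla$ presents $\nabla\Xi$ as an extension of $\nabla$ by $1\langle1\rangle$ whose class is a generator. This proves (2).

The map $\varepsilon\,\Xi\colon\nabla\Xi\to\Xi/\alpha$ is an integer multiple of $\varphi$ modulo $\alpha$. Composing with $\Xi\to1$ shows that the multiple is $1$. Since $\Xi\Xi=\nabla\Xi\times_{\Xi/\alpha}\Xi$, we obtain $\mu$.

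Finally, $\Xi^\vee\langle1\rangle$ is an extension of $1$ by $\Delta$ whose class is a generator, so it is isomorphic to $\Xi$. The map $\Xi^\vee\langle1\rangle\to\Xi$ defined by the copairing commutes with the projections to $1$. It is therefore an isomorphism. ∎

We also write $\kappa_s$ for the generic isomorphism $\nabla_s\nabla_s\to1$ in $\mathcal H$ given by the formula in (2), with the inclusion $I_\alpha\to R$ in place of $\alpha$. An isomorphism (3.1) preserves $\varepsilon$ up to sign, by (1). It then carries $\kappa_s$ to $\kappa_t$, by the uniqueness in (2).

**Lemma 3.4.** *For tilting words $\Xi,\Xi'$, the associated gradeds of $\underline{\mathrm{Hom}}(\Xi,\nabla_w)$ and $\underline{\mathrm{Hom}}(\Xi,\Xi')$ are finite free $S$-modules in cohomological degree $0$.*

*Proof.* Work in $\mathrm{gr}\,\mathcal H$. By Lemma 3.3(2), $\nabla_w\Xi_s$ is an extension of grading shifts of $\nabla_w$ and $\nabla_{ws}$. Hence $\nabla_w\Xi^\vee$ and $\Xi'\Xi^\vee$ are filtered by objects $\nabla_x\langle n\rangle$. Now apply (H4). ∎

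So tilting words form an ordinary monoidal category $\mathrm{Tilt}$, enriched in flat objects. Let $\mathcal P$ be its category of enriched presheaves, with Day convolution. The realization functor $\mathcal P\to\mathcal H$ is monoidal and restricts to an equivalence
$$\mathcal P^c\cong\mathcal H^c. \tag{3.2}$$
Indeed, its unit and counit can be tested after applying $\mathrm{gr}$. There, tilting words generate the same thick subcategory as the $\nabla_w$.

Let $\mathcal D$ be the rationalization of the stable subcategory of $\mathrm{gr}\,\mathcal H$ generated by grading shifts of tilting words. By Lemma 3.4 it is the bounded homotopy category of the additive category they span.

**Lemma 3.5.** *There is an exact monoidal functor $\chi\colon\mathcal D\to\mathrm D^b(\mathbf Q)$ which kills every $\Xi_s$, sends $\nabla_\omega$ to $\mathbf Q$, and is the fiber at $0$ on $S$-modules.*

*Proof.* Divide the additive category by the monoidal ideal generated by the $\Xi_s$ and by $\Lambda\subset S$.

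Suppose that $\mathrm{id}_1$ lies in this ideal. Then $1$ is a retract of a shifted word containing some $\Xi_s$. After conjugation we may take this word to be $\Xi_sM$. Any map $\Xi_sM\to1$ factors through $\Xi_s\Xi_s^\vee\cong\Xi_s\oplus\Xi_s\langle-1\rangle$. So $1$ is a retract of a shift of $\Xi_s$. This is impossible, as $\Xi_s$ is indecomposable of generic rank two.

The quotient is therefore semisimple, with simple objects $\nabla_\omega\langle n\rangle$. By (H5) it has a monoidal functor to vector spaces. Extend this functor to complexes. ∎

### 3.3. The generic comparison

Let $\mathcal H,\mathcal H'$ be Hecke data. Choose identifications $\chi F(g)=\chi'F'(g)$ on the generators of $\mathbb F$ and extend them multiplicatively. For $I_\alpha$ take the canonical one, and for $\sigma_s$ take the one matching the isomorphisms $\chi(\eta_s)$ and $\chi'(\eta_s')$.

By Lemma 2.2(3), $\mathrm{Aut}(1)=\{\pm1\}$. So for $n\in N_1$ each datum contains exactly two isomorphisms $F(n)\cong m(n)$. We say that such isomorphisms $f$ in $\mathcal H$ and $f'$ in $\mathcal H'$ *have the same sign* if $\chi(f)$ is a positive multiple of $\chi'(f')$.

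**Lemma 3.6.** *Let $\overline E$ be a central extension of $P=\ker(\mathrm{Br}\to W)$. Suppose that $\mathrm{Br}$ acts on $\overline E$, lifting conjugation, and that each $p\in P$ acts as conjugation by a lift of $p$. Suppose given, for every conjugate $\tau$ of a $\sigma_s$, a lift of $\tau^2$, equivariantly in $\tau$. Then there is a unique section $P\to\overline E$ with these values, and it is equivariant.*

*Proof.* We have $P=\pi_1(M)$, where $M$ is the hyperplane complement, and the $\tau$ are the half-turns around hyperplanes. Let $U\subset\Lambda\otimes\mathbf C$ be the complement of the pairwise intersections of hyperplanes, and put $D=U\setminus M$. As $U$ is 2-connected, the Gysin sequence gives $H_1(M)=H_0(D)$ and a surjection $H_1(D)\to H_2(M)$.

Thus $H_1(P)$ is free on the set of hyperplanes. The group $H_2(P)$ is generated by tori, each spanned by some $\tau^2$ and a loop $p$ parallel to its hyperplane. Such a $p$ commutes with $\tau$, so it fixes the lift of $\tau^2$. Hence the class of $\overline E$ vanishes on $H_2(P)$, and $\overline E$ splits.

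Half-turns around one hyperplane are $P$-conjugate, so exactly one section takes the prescribed values. It is equivariant by uniqueness. ∎

**Proposition 3.7.** *There is a $K$-linear monoidal equivalence $\Psi$ between the generic categories of finite sums of the objects $F(g)$ and $F'(g)$, with the following properties.*

1. *$\Psi F(g)=F'(g)$ and $\Psi(\kappa_s)=\kappa'_s$.*
2. *For $n\in N_1$, it sends an isomorphism $F(n)\cong m(n)$ in $\mathcal H$ to the one of the same sign in $\mathcal H'$.*

*Proof.* For $n\in N$, the objects $F(n)$ and $F'(n)$ are generically isomorphic to the same Tate twist of $1$, by (H2) and (H3). Let $E$ be the group of pairs $(n,\psi)$, where $\psi$ is an $\mathrm{Aut}_K(K)$-equivariant bijection between the two sets of such isomorphisms. This is a central extension of $N$, on which $\mathbb F$ acts by conjugation.

By (H4), the generic mapping object between $F(g)$ and $F(h)$ vanishes unless $gh^{-1}\in N$. In that case it is free of rank one over $K$, up to a Tate twist. So a section of $E\to N$ defines a functor $\Psi$, which is monoidal if the section is equivariant.

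Matching isomorphisms of the same sign, and using the inclusions $I_\alpha\subset K$, gives an equivariant section over $N_1$. Let $\overline E$ be the quotient by its image. It is a central extension of $N/N_1=P$.

The pairs $(\kappa_s,\kappa_s')$ and their conjugates lift the elements $\tau^2$ to $\overline E$. These lifts depend only on $\tau$, since isomorphisms (3.1) preserve $\kappa$. Lemma 3.6 now provides the required section. ∎

### 3.4. Proof of Theorem 3.2

Through the decomposition $\Xi_s=1\oplus\nabla_s$, the functor $\Psi$ acts on generic maps between tilting words. By (3.2) and symmetry, it suffices to show that $\Psi$ carries $\underline{\mathrm{Hom}}_{\mathcal H}(\Xi,\Xi')$ into $\underline{\mathrm{Hom}}_{\mathcal H'}(\Xi,\Xi')$. The obstruction is a map
$$\underline{\mathrm{Hom}}_{\mathcal H}(\Xi,\Xi')\to(K/R)\otimes_R\underline{\mathrm{Hom}}_{\mathcal H'}(\Xi,\Xi')$$
of flat objects. Its vanishing can therefore be checked on rational associated gradeds.

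So we work in $\mathcal D$ and $\mathcal D'$, and suppress grading shifts. Call a generic map $f$ *regular* if $f$ comes from $\mathcal D$ and $\Psi(f)$ comes from $\mathcal D'$. Regular maps are closed under composition, products and $S_{\mathbf Q}$-linear combinations.

*Step 1: rank one.* The following maps are regular, because their generic matrices are the same expressions in $\alpha$ and $\kappa_s$ on both sides:

- the projections from $\Xi_s$ to $1$ and $\nabla_s$, and $\alpha$ times the two inclusions;
- $\kappa_s$ and $\alpha\kappa_s^{-1}$;
- $\varphi^{\pm1}$, $\mu$, and the evaluation and coevaluation of $\Xi_s$.

*Step 2: conjugation.* If $g$ and $h$ have the same image in $\mathrm{Br}$, any isomorphism $F(g)\cong F(h)$ is regular by Proposition 3.7(2).

If $g\sigma_sg^{-1}=\sigma_t$ in $\mathrm{Br}$, there is a regular isomorphism $F(g)\Xi_s\cong\Xi_tF(g)$ covering an isomorphism $F(g)\nabla_s\cong\nabla_tF(g)$. To see this, choose the sign of (3.1) so that it preserves $\varepsilon$, or equivalently $\eta$. This condition is detected by $\chi$, so it also holds for the image under $\Psi$.

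In particular we may collect the letters $\nabla_\omega$ at the end of a word and cancel them. From now on words involve only the $\Xi_s$.

*Step 3: rank two.* Let $x=sts\cdots$ and $y=tst\cdots$ be the two sides of a braid relation, and identify $\nabla_x=\nabla_y$. Let $\mathfrak j\subset S_{\mathbf Q}$ be the ideal of endomorphisms of $\nabla_x$ that are covered by a regular map $\Xi_x\to\Xi_y$. We claim that $\mathfrak j$ lies in no prime of height one.

By Step 1, $\mathfrak j$ contains the product of the positive roots of the dihedral subsystem. Fix one such root $\gamma$. Write $x=urv$ and $y=u'r'v'$, with letters $r,r'$ such that $u(\alpha_r)$ and $u'(\alpha_{r'})$ equal $\pm\gamma$. Let a bar denote reversal of words. Then $z=\overline{u'}u=v'\overline v$ is a reduced word, and $\sigma_z\sigma_r=\sigma_{r'}\sigma_z$. Consider the composite
$$\Xi_x\to\nabla_u\Xi_r\nabla_v\to\nabla_{u'}\nabla_z\Xi_r\nabla_v\cong\nabla_{u'}\Xi_{r'}\nabla_z\nabla_v\to\nabla_{u'}\Xi_{r'}\nabla_{v'}\to\Xi_y .$$
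The four arrows are, in order:

- a product of projections;
- the insertion of $\nabla_{u'}\nabla_{\overline{u'}}$ by maps $\alpha\kappa^{-1}$;
- the removal of $\nabla_{\overline v}\nabla_v$ by maps $\kappa$;
- a product of $\alpha$ times inclusions.

The composite is regular by Steps 1 and 2. On the quotients obtained by replacing each $\Xi$ by $\nabla$, every arrow becomes invertible once the roots attached to the letters of $u'$, $v$ and $v'$ are inverted. None of these roots is proportional to $\gamma$. So $\mathfrak j$ contains an element prime to $\gamma$, which proves the claim.

*Step 4: light leaves.* Call a map of $S_{\mathbf Q}$-modules *almost surjective* if its cokernel is supported in codimension $\ge2$. We claim that for every word $\Xi$ and every reduced word $x$, the map
$$\mathrm{Reg}(\Xi,\Xi_x)\to\underline{\mathrm{Hom}}(\Xi,\nabla_x)$$
is almost surjective, where $\mathrm{Reg}$ denotes regular maps. By Step 3, this depends only on the element that $x$ represents. For $\Xi=1$ it follows from (H4).

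Assume the claim for $\Xi$, and let $xs$ be reduced. By Lemma 3.4, $\underline{\mathrm{Hom}}(\Xi,\nabla_x\Xi_s)$ is an extension of $\underline{\mathrm{Hom}}(\Xi,\nabla_{xs})$ by $\underline{\mathrm{Hom}}(\Xi,\nabla_x)$. Hence
$$\mathrm{Reg}(\Xi,\Xi_x\Xi_s)\to\underline{\mathrm{Hom}}(\Xi,\nabla_x\Xi_s)$$
is almost surjective. Composing with $\mu$ on the left side and $\varphi^{-1}$ on the right side, the same follows for
$$\mathrm{Reg}(\Xi,\Xi_{xs}\Xi_s)\to\underline{\mathrm{Hom}}(\Xi,\nabla_{xs}\Xi_s).$$
By the self-duality of $\Xi_s$, these are the claims for $(\Xi\Xi_s,x)$ and $(\Xi\Xi_s,xs)$. This completes the induction.

Take $x$ empty and use duality. We find that every map between tilting words in $\mathcal D$ is regular away from codimension two. The mapping objects in $\mathcal D'$ are free over $S_{\mathbf Q}$, so every such map is regular.

Thus $\Psi$ identifies the two categories $\mathrm{Tilt}$. It preserves the maps $\Xi_s\to1$ and the objects $\nabla_\omega$, and hence all the $F(g)$. ∎

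### 3.5. Normalization

We will verify (H3) by means of the following lemma.

**Lemma 3.8.** *Let a monoidal category with $\underline{\mathrm{End}}(1)=R$ act, on either side, on a category containing an object $k$ with $R\cong\underline{\mathrm{End}}(k)$. Let $\nabla$ be an invertible object that acts on $R$ as $s$ and fixes $k$ up to isomorphism. Suppose there is a cofiber sequence*
$$L\nabla^{-1}[n]\to\nabla\to M,$$
*with $L$ a line and $M$ a nonzero dualizable $R$-module. Then $n=0$, $L\cong I_\alpha$ and $M\cong R/I_\alpha$.*

*Proof.* We may assume the action is on the left. Acting on $k$ gives a cofiber sequence $L[n]\to R\to M$. Left and right multiplication by $R$ differ by $s$ on $\nabla$, and agree on $M$. So $S\to H^0(\mathrm{gr}\,M)$ kills $\lambda-s\lambda=\alpha$, where $\langle\lambda,\alpha^\vee\rangle=1$.

This forces $n=0$, and shows that $\mathrm{gr}\,L\to S$ is given by a divisor of $\alpha$. Since $M\ne0$ and $\alpha$ is primitive, this divisor is $\pm\alpha$. Thus $M$ is flat, and $I_\alpha\to M$ vanishes by Lemma 2.2(3). The induced map $R/I_\alpha\to M$ is an isomorphism on associated gradeds. ∎

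## 4. The motivic Steinberg stack

In this section we define the spectral category and equip its monodromic version with a Hecke datum.

### 4.1. Definitions

Let $\hat B=\hat T\hat U$ be the negative Borel subgroup. Let $\mathbf G_m$ act on $\hat G$ through the adjoint torus, with weight $1$ on the simple root spaces. For a parabolic $H\supset\hat B$ put
$$\mathrm{Rep}(H)=\mathrm{IndCoh}\big(\mathbf B(H\rtimes\mathbf G_m)\big)\otimes_{\mathcal C_{\mathrm r}}\widehat{\mathcal C}.$$
Let $H'\subset H$ be a smooth normal subgroup. Conjugation commutes with power maps, so $\mathcal O(H')/\mathfrak m^n$ is a flat comodule algebra in $\mathcal C$. It is a finite extension of the $\mathrm{Sym}^j(\mathfrak h'^*)(j)$, and so defines a commutative algebra in $\mathrm{Rep}(H)$. Let $\mathcal Q(H'/H)$ be the category of modules over the limit $\mathcal O(H'^{\mathrm{mot}})$. Its associated graded is $\mathrm{IndCoh}(\mathfrak h'/(H\rtimes\mathbf G_m))$.

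Put
$$\mathcal Z=\mathcal Q(\hat G/\hat G),\qquad\mathcal M=\mathcal Q(\hat B/\hat B),\qquad\mathcal N=\mathcal Q(\hat U/\hat B)=\mathcal M\otimes_R\mathbf Z .$$
These are generated by dualizable atomic objects. Hence $\mathrm{End}_{\mathcal Z}(\mathcal N)=\mathcal N\otimes_{\mathcal Z}\mathcal N$, and likewise for $\mathcal H_{\mathrm{sp}}:=\mathrm{End}_{\mathcal Z}(\mathcal M)$. Define $\widetilde{\mathrm{St}}$ like $\mathrm{St}$, with $\hat{\mathfrak b}$ in place of $\hat{\mathfrak n}$.

**Lemma 4.1.** *Integral transforms give fully faithful monoidal functors $\mathrm{Coh}(\mathrm{St})\to\mathrm{gr}\,\mathrm{End}_{\mathcal Z}(\mathcal N)$ and $\mathrm{Coh}(\widetilde{\mathrm{St}})\to\mathrm{gr}\,\mathcal H_{\mathrm{sp}}$.*

*Proof.* By base change (cf. [DT, §5]), the target is $\mathrm{Ind}(\mathcal T)$, where $\mathcal T$ is the thick subcategory generated by the line bundles $\mathcal O(\lambda)\boxtimes\mathcal O(\mu)\langle n\rangle$. The functor is the restricted Yoneda embedding.

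Every coherent sheaf is a quotient of a vector bundle in $\mathcal T$. So, for coherent $\mathcal F$ and any $n$, the maps $P\to\mathcal F$ with cofiber in degrees $\le-n$ are cofinal among all maps from objects of $\mathcal T$. Hence $\mathrm{Map}(\mathcal F,\mathcal F')=\lim\mathrm{Map}(P,\mathcal F')$ for coherent $\mathcal F'$. ∎

**Definition 4.2.** The category $\mathrm{Coh}(\mathrm{St}^{\mathrm{mot}})$ is the full monoidal subcategory of $\mathcal N\otimes_{\mathcal Z}\mathcal N=\mathrm{End}_{\mathcal Z}(\mathcal N)$ of objects whose associated graded is coherent. We define $\mathcal H^c_{\mathrm{sp}}\subset\mathcal H_{\mathrm{sp}}$ in the same way.

### 4.2. Kernels in rank one

An element $x\in\hat{\mathfrak b}$ defines a vector field $\xi_x$ on $\hat G/\hat B$ which vanishes at the base point $o$. The stack $\widetilde{\mathrm{St}}$ is the derived zero locus of $\xi$ in $\hat{\mathfrak b}\times\hat G/\hat B$, modulo $\hat B\rtimes\mathbf G_m$. The unit is the structure sheaf of $\hat{\mathfrak b}\times o$.

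Let $J_\lambda=\mathcal O(\lambda)\otimes-$. For a minimal parabolic $\hat P_s$, let $\pi^*\colon\mathcal Q(\hat P_s/\hat P_s)\to\mathcal M$ be restriction, with right adjoint $\pi_*$, and put $\Theta_s=\pi^*\pi_*$. The kernel of $\mathrm{gr}\,\Theta_s$ is the Koszul complex $[\Omega^1\langle1\rangle\to\mathcal O]$ of $\xi$ on $\hat{\mathfrak b}\times\hat P_s/\hat B$. The zero divisor of $\xi$ there is $(\hat{\mathfrak b}\times o)+Z_s$ for an effective divisor $Z_s$. Put
$$\overline\nabla_s=\mathcal O_{Z_s}=[\Omega^1(o)\langle1\rangle\to\mathcal O],\qquad\overline\Delta_s=\mathcal O_{Z_s}(-o)=[\Omega^1\langle1\rangle\to\mathcal O(-o)].\tag{4.1}$$
There are cofiber sequences $\overline\Delta_s\to\mathrm{gr}\,\Theta_s\to1$ and $1\langle1\rangle\to\mathrm{gr}\,\Theta_s\to\overline\nabla_s$. The composite $1\langle1\rangle\to1$ is $\pm\alpha$.

**Lemma 4.3.** *We have $\overline\Delta_s\cong\overline\nabla_s^{-1}\langle1\rangle$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $\overline\nabla_sJ_{s\lambda}\overline\nabla_s\cong J_\lambda$ up to a grading shift.*

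*Proof.* The dualizing sheaf of $Z_s$ over $\hat{\mathfrak b}$ is $\mathcal O(-o)\langle-1\rangle$, so $\overline\Delta_s\langle-1\rangle$ is right adjoint to $\overline\nabla_s$. Both functors are linear over representations of $\hat P_s$. Over these, $\mathrm{gr}\,\mathcal M$ is generated by $\mathcal O$ together with either $\mathcal O(\lambda)$ or $\mathcal O(s\lambda)$.

By (4.1), up to grading shifts, both functors fix $\mathcal O$, while $\overline\nabla_s\mathcal O(s\lambda)=\mathcal O(\lambda)$ and $\overline\Delta_s\mathcal O(\lambda)=\mathcal O(s\lambda)$. On these generators, the unit and counit generate the relevant free $S$-modules of maps. So they are isomorphisms.

The second claim follows from $\mathcal O(-o)\cong\mathcal O(s\lambda)\boxtimes\mathcal O(-\lambda)$. ∎

### 4.3. A weight estimate

Let $\mathcal K=\mathcal K_1\cdots\mathcal K_n$ with $\mathcal K_j\in\{\overline\nabla_{s_j},\overline\Delta_{s_j}\}$. For $e\in\{0,1\}^n$ put $\beta_j=s_1^{e_1}\cdots s_j^{e_j}(\alpha_{s_j})$. Call $e$ *admissible* if $s_1^{e_1}\cdots s_n^{e_n}=1$ and, whenever $e_j=0$,
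$$\beta_j<0\ \text{ if }\mathcal K_j=\overline\nabla_{s_j},\qquad\beta_j>0\ \text{ if }\mathcal K_j=\overline\Delta_{s_j}.\tag{4.2}$$

**Proposition 4.4.**

1. *If $\lambda\neq0$ is dominant, then $\underline{\mathrm{Hom}}(1,J_\lambda\mathcal K)=0$.*
2. *If no $e$ is admissible, then $\underline{\mathrm{Hom}}(1,\mathcal K)=0$.*
3. *If $(1,\dots,1)$ is the only admissible $e$, then $\underline{\mathrm{Hom}}(1,\mathcal K)=S\langle k\rangle$, where $k$ is the number of positive $\beta_j$.*

*Proof.* Let $i$ be the embedding of the zero locus of $\xi$ into $\hat{\mathfrak b}\times\hat G/\hat B$. We first bound the $\hat T$-weights of the local cohomology $R\Gamma_o(i_*\mathcal K)$.

Let $p\colon\mathrm{BS}\to\hat G/\hat B$ be the Bott–Samelson map of $(s_1,\dots,s_n)$. Then $i_*\mathcal K$ is the direct image of a finitely filtered complex with associated graded $\mathcal O(\hat{\mathfrak b})\otimes E$. Here $E=E_1\otimes\dots\otimes E_n$, and $E_j$ is the sum of the two terms of (4.1) for the $j$-th $\mathbf P^1$-fibration.

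The fixed points of $\mathrm{BS}$ are the $e\in\{0,1\}^n$, with tangent weights $\beta_j$. The fiber $p^{-1}(o)$ is paved by the Białynicki-Birula cells $C_e$ with $s_1^{e_1}\cdots s_n^{e_n}=1$. The tangent space of $C_e$ at $e$ carries the negative $\beta_j$, and the normal space $\nu$ carries the positive ones. The local cohomology of $E$ along $C_e$ is filtered, with associated graded
$$E|_e\otimes\det\nu\otimes\mathrm{Sym}(\nu\oplus T_e^*C_e)[-\dim\nu].$$
Let $|\beta_j|$ be the positive root among $\pm\beta_j$. The $j$-th factor of $E|_e\otimes\det\nu$ has two weights:

- $0$ and $|\beta_j|$, if $e_j=1$;
- $0$ twice, if $e_j=0$ and (4.2) holds;
- $|\beta_j|$ twice, if $e_j=0$ and (4.2) fails.

In the first case the weight zero line is $\mathbf Z\langle1\rangle$ if $\beta_j>0$, and $\mathbf Z$ otherwise. After the shift by $-\dim\nu$ it lies in cohomological degree $0$. The ring $\mathcal O(\hat{\mathfrak b})$ has weights in $\mathbf N\Phi^+$, with weight zero part $S$. So $R\Gamma_o(i_*\mathcal K)$ has weights in $\mathbf N\Phi^+$, and only admissible $e$ contribute to weight zero.

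We now pass to mapping objects in three steps.

- The cofiber of $i^*i_*1\to1$ is an extension of grading shifts of $1\otimes\bigwedge^j(\hat{\mathfrak g}/\hat{\mathfrak b})^*[j+1]$, for $j\ge1$. Iterating, $\underline{\mathrm{Hom}}(1,\mathcal K)$ is the limit of a tower that starts with $\underline{\mathrm{Hom}}(i_*1,i_*\mathcal K)$. Its further layers are built from $\underline{\mathrm{Hom}}(i_*1,i_*\mathcal K\otimes V)$, with $V$ a nonempty tensor product of such $\bigwedge^j(\hat{\mathfrak g}/\hat{\mathfrak b})$.
- The object $\underline{\mathrm{Hom}}(i_*1,M)$ is the $\hat B$-cohomology of a complex which, $\hat T$-equivariantly, is the Koszul complex $R\Gamma_o(M)\otimes\bigwedge^\bullet(\hat{\mathfrak g}/\hat{\mathfrak b})$.
- The $\hat B$-cohomology is computed by the $\hat T$-invariants of $-\otimes\mathcal O(\hat U)^{\otimes\bullet}$.

All auxiliary factors have weights in $\mathbf N\Phi^+$, and have weight zero only on constants. So $\underline{\mathrm{Hom}}(1,\mathcal K)$ is the weight zero part of $R\Gamma_o(i_*\mathcal K)$, which gives (2) and (3). For (1), all weights lie in $\lambda+\mathbf N\Phi^+$, which does not contain $0$. ∎

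For $n=0$ we obtain $\underline{\mathrm{End}}(1)=R$ in $\mathcal H_{\mathrm{sp}}$. The same weight argument gives $\underline{\mathrm{End}}(\mathcal O)=R$ in $\mathcal M$.

If $s_1\cdots s_n$ is reduced, then $\beta_j>0$ at the first $j$ with $e_j=0$. Hence
$$\underline{\mathrm{Hom}}(1,\overline\nabla_{s_1}\cdots\overline\nabla_{s_n})=0\quad\text{for every nonempty reduced word.}\tag{4.3}$$

**Lemma 4.5.** *The objects $J_\lambda\overline\nabla_{s_1}\cdots\overline\nabla_{s_n}\langle k\rangle$, for reduced words, generate $\mathrm{Coh}(\widetilde{\mathrm{St}})$ as a thick subcategory.*

*Proof.* The reduced preimage of the Schubert cell of $w\in W_0$ is the quotient of $\hat{\mathfrak b}\cap{}^w\hat{\mathfrak b}$ by $(\hat B\cap{}^w\hat B)\rtimes\mathbf G_m$. Coherent sheaves on it are generated by characters. The kernel of a reduced word for $w$ is supported over the Schubert variety. Away from the boundary, it is the structure sheaf of this stratum. Now use induction on the support and the localization sequence. ∎

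### 4.4. The spectral Hecke datum

By (4.3), $\underline{\mathrm{Hom}}(1,\Theta_s)$ is a line. Put
$$\nabla_s=\mathrm{cofib}\big(\underline{\mathrm{Hom}}(1,\Theta_s)\to\Theta_s\big),\qquad\Delta_s=\mathrm{fib}(\Theta_s\to1).$$
These lift $\overline\nabla_s$ and $\overline\Delta_s$, so they are invertible.

**Proposition 4.6.** *The objects $\nabla_s$ and $J_\lambda$ form a Hecke datum in $\mathcal H_{\mathrm{sp}}$, and the two definitions of $\mathcal H^c_{\mathrm{sp}}$ agree.*

*Proof.* If two invertible objects have isomorphic associated gradeds, they differ by a line, namely their mapping object. We determine such lines by acting on $\mathcal O\in\mathcal M$.

(H1) holds because the two projections $Z_s\to\hat{\mathfrak t}$ differ by $s$.

For (H3), the composite $\mathcal O\to\Theta_s\mathcal O\to\nabla_s\mathcal O$ is an isomorphism. The cofiber of $\Delta_s\to\nabla_s$ is that of $\underline{\mathrm{Hom}}(1,\Theta_s)\to R$. Now Lemma 3.8 applies, and it also gives $\Delta_s\cong I_\alpha\nabla_s^{-1}$.

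For (H2), first let $\langle\lambda,\alpha^\vee\rangle=0$. Then $\mathcal O(\lambda)$ comes from $\hat P_s$, so $J_\lambda$ commutes with $\nabla_s$. Next let $\langle\lambda,\alpha^\vee\rangle=1$. The $\hat P_s$-module $V$ induced from $\lambda$ is an extension of $\lambda$ by $(s\lambda)(-1)$, and $\Theta_s\mathcal O(\lambda)=V\otimes\mathcal O$. So $\Delta_s\mathcal O(\lambda)=\mathcal O(s\lambda)(-1)$, and therefore
$$\nabla_sJ_{s\lambda}\nabla_s\mathcal O=I_\alpha\mathcal O(\lambda)(1).$$
Together with Lemma 4.3, this gives the required relation.

Now let $x,y$ be the two sides of a finite braid relation of length $l$, and consider $\mathcal K=\overline\nabla_y\overline\Delta_{\overline x}$. Condition (4.2) fails at the first zero of any $e$, so only $(1,\dots,1)$ is admissible, and it has $k=l$. Thus $\underline{\mathrm{Hom}}(\overline\nabla_x,\overline\nabla_y)=S$, generated in degree zero, and symmetrically.

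After inverting $d$, both kernels become the structure sheaf of the same component of $\widetilde{\mathrm{St}}$. So the composite of the two generators is an integer which is a unit in $S[1/d]$. As $d$ is primitive, it is $\pm1$. Since $\nabla_x$ and $\nabla_y$ both fix $\mathcal O$, we get $\nabla_x\cong\nabla_y$.

For $w\in W_0$, (H4) is (4.3). Otherwise $w\in W_0\lambda W_0$ with $\lambda\ne0$ dominant. Both $\sigma_w$ and $\theta_\lambda$ arise from the minimal element of this double coset by multiplying on both sides with finite braids. So $\sigma_w$ is conjugate to $\theta_\lambda b$ for a finite braid $b$, and Proposition 4.4(1) applies.

For (H5), base change to a rational Kostant section. This is a monoidal functor to $S_{\mathbf Q}$-bimodules which sends $\nabla_\omega$ to the graph of $\omega$. Graphs compose associatively.

The last claim is Lemma 4.5. ∎

## 5. Monodromic motives on the affine flag variety

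In this section we construct the automorphic Hecke datum.

### 5.1. Definitions

Let $\mathsf H=\mathrm{DTM}(\mathcal I\backslash\mathrm{Fl})$ and $\widehat{\mathsf H}=\mathsf H\otimes_{\mathcal C}\widehat{\mathcal C}$. By [CHS2, §§4–5], $\mathsf H$ is monoidal. Its standard objects $\Delta^{\mathrm{eq}}_w$ multiply when lengths add, and $\Delta_s^{\mathrm{eq}}$ has inverse $\nabla_s^{\mathrm{eq}}(1)$.

The objects supported at the base point form a monoidal subcategory $\mathcal E=\mathrm{DTM}(\mathbf BT)\otimes_{\mathcal C}\widehat{\mathcal C}$. Let $\mathfrak a\in\mathcal E$ be the $*$-pushforward of $\mathbf Z$ along $\operatorname{Spec}\mathbf Z\to\mathbf BT$. It is a dualizable commutative algebra, tensoring with it is conservative, and $\mathrm{Mod}_{\mathfrak a}(\mathcal E)=\widehat{\mathcal C}$. Put
$$\mathcal H_{\mathrm{aut}}=\mathrm{Bimod}_{\mathfrak a}(\widehat{\mathsf H}),\qquad\delta=\mathfrak a\otimes\mathfrak a^\vee .$$
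Thus $\mathcal H_{\mathrm{aut}}$ consists of unipotently monodromic motives on $\mathcal U\backslash LG/\mathcal U$, where $\mathcal U\subset\mathcal I$ is the pro-unipotent radical. The endomorphism algebra $\delta$ of $\mathfrak a$ receives a map from $\mathfrak a$, so it is an algebra in $\mathcal H_{\mathrm{aut}}$.

**Lemma 5.1.** *In $\mathcal H_{\mathrm{aut}}$ we have $\underline{\mathrm{End}}(1)\cong R$, and $\delta$ is the $R$-algebra $\mathbf Z$.*

*Proof.* We have $\mathrm{Bimod}_{\mathfrak a}(\mathcal E)=\mathrm{Mod}_A(\widehat{\mathcal C})$, where $A$ is the cohomological motive of $T$. The unit is the augmentation module $\mathbf Z$, and $\delta=A^\vee$. So $\underline{\mathrm{End}}(1)$ is dual to the bar construction of $A$.

As $\mathrm{gr}\,A$ is an exterior algebra, $\underline{\mathrm{End}}(1)$ is flat with associated graded $S$. Rationally $A$ is a free commutative algebra, so the truncations of $\underline{\mathrm{End}}(1)$ are rationally split. By Eilenberg–Moore, their $\ell$-adic realizations are the truncations of the completed group ring of $\pi_1^{(\ell)}(T)=\Lambda\otimes\mathbf Z_\ell(1)$. These are the Adams lattices defining $R$, so Lemma 2.4 gives the first claim.

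Next, $\underline{\mathrm{Hom}}(1,\delta)=\mathbf Z$. It has a unique $R$-algebra structure, by (M1). The counit from this algebra to $\delta$ is an isomorphism, by Koszul duality for $\mathrm{gr}\,A$. ∎

Let $n\in N_G(T)(\mathbf Z[t^{\pm1}])$ lift $w\in W$. On the stratum of $w$, the element $n$ identifies the left and right $T$-torsors up to the automorphism $w$ of $T$. This makes $\Delta[n]=\mathfrak a\Delta_w^{\mathrm{eq}}$ an invertible bimodule, acting on $R$ as $w$. Multiplication of cells gives associative isomorphisms
$$\Delta[n]\Delta[n']\cong\Delta[nn']\quad\text{when lengths add.}\tag{5.1}$$

Put $\nabla[n]=\Delta[n^{-1}]^{-1}(-l(w))$. For a lift $\dot s$ of a simple reflection, $\nabla[\dot s]$ is the $*$-extension of the restriction of $\Delta[\dot s]$ to its stratum. Indeed, the product of $\Delta[\dot s^{-1}]$ with this $*$-extension is supported at the base point, by the equivariant statement. By base change its stalk there is $1\otimes R\Gamma_c(\mathbf A^1)[2]=1(-1)$, since the identifications given by $\dot s$ and $\dot s^{-1}$ are mutually inverse.

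Let $\mathcal H_{\mathrm{aut}}^c$ consist of the objects whose associated graded lies in the thick subcategory generated by the $\mathrm{gr}\,\Delta[n]\langle k\rangle$.

**Proposition 5.2.** *The functor $M\mapsto\mathfrak aM\mathfrak a^\vee$ is a monoidal equivalence $\widehat{\mathsf H}\cong\mathrm{Bimod}_\delta(\mathcal H_{\mathrm{aut}})$. It identifies $\mathsf H^{\mathrm{lc}}$ with the bimodules whose underlying object lies in $\mathcal H_{\mathrm{aut}}^c$.*

*Proof.* The first claim is Morita theory, since $\mathfrak a$ is dualizable and conservative.

The category $\mathsf H$ is generated by compact objects whose mapping objects into $\mathsf H^{\mathrm{lc}}$ are compact motives. So $\mathsf H^{\mathrm{lc}}\to\widehat{\mathsf H}$ is fully faithful, by Lemma 2.2(2). Since $\mathcal E$ is the category of modules over the homological motive of $T$, the image consists of the objects with finite support and compact stalks $M_w$.

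On the stratum of $w$, the object $\mathfrak aM\mathfrak a^\vee$ is $\Delta[n]\,(\delta\otimes M_w)$. It lies in $\mathcal H^c_{\mathrm{aut}}$ exactly when the support is finite and each $\mathrm{gr}\,M_w$, with trivial action of $\Lambda$, is perfect over $S$. The latter means that $M_w$ is compact. ∎

### 5.2. The exponential normalization

As the center of $G$ is connected, the cocharacter $\hat\rho$ of $T_{\mathrm{adj}}$ lifts to $T$. We may therefore view the group $U^{\exp}$ of [CHS3, §4.1] as a subgroup of $B$.

By [CHS3, §5.5], the category $\mathrm{DTM}_{\exp}(G/B)$ is a right module over $\mathrm{DTM}(B\backslash G/B)$. Only the big cell supports exponential motives, and $!$-extension from the open $U^{\exp}$-orbit, which is free, gives $\mathcal C\cong\mathrm{DTM}_{\exp}(G/B)$.

It follows that right $\mathfrak a$-modules in $\mathrm{DTM}_{\exp}(G/B)\otimes_{\mathcal C}\widehat{\mathcal C}$ form a free module of rank one over $\mathrm{Mod}_A$. Let $k$ be its generator. The objects $\nabla[\dot s]$, for simple $s\in W_0$, act on this module.

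The $A$-module $k\nabla[\dot s]$ has invertible underlying motive, so it is the twist of $k$ by a shifted line. Hence there is a shifted line $L$ such that
$$\nabla_s:=\nabla[\dot s]L\quad\text{satisfies}\quad k\nabla_s\cong k .$$
Put $J_\lambda=\nabla[\lambda(t)]$ for dominant $\lambda$, and extend multiplicatively.

**Proposition 5.3.** *The objects $\nabla_s$ and $J_\lambda$ form a Hecke datum in $\mathcal H_{\mathrm{aut}}$.*

*Proof.* (H1) is clear.

For (H3), the objects $\Delta[\dot s]$ and $\Delta[\dot s^{-1}]$ differ by a line, so $\Delta[\dot s]L$ is a shifted line times $\nabla_s^{-1}$. The canonical map $\Delta[\dot s]L\to\nabla_s$ has a nonzero cofiber supported at the base point. Acting on $k$ shows that this cofiber is the cone of a map of shifted lines. Lemma 3.8 now gives (H3), and shows that $\Delta[\dot s]L\cong I_\alpha\nabla_s^{-1}$.

On the other hand, $I_\alpha\nabla_s^{-1}=I_\alpha L^{-1}\Delta[\dot s^{-1}](1)$. Passing to $*$-extensions, we obtain a second formula
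$$\nabla_s\cong I_\alpha L^{-1}\nabla[\dot s^{-1}](1).\tag{5.2}$$

By (5.1), the $\nabla[n]$ define a homomorphism from $\mathrm{Br}\times_WN_G(T)(\mathbf Z[t^{\pm1}])$ to isomorphism classes of invertible objects. So $J_\lambda$ commutes with $\nabla_s$ if $\langle\lambda,\alpha^\vee\rangle=0$. If $\langle\lambda,\alpha^\vee\rangle=1$, then $\nabla[\dot s]J_{s\lambda}\nabla[\dot s^{-1}]\cong J_\lambda$. Using the definition of $\nabla_s$ on the left and (5.2) on the right, $L$ cancels and
$$\nabla_sJ_{s\lambda}\nabla_s\cong I_\alpha J_\lambda(1).$$
The braid relations hold up to shifted lines. These are trivial because both sides fix $k$. This proves (H2).

(H4) holds because $\underline{\mathrm{Hom}}(\Delta[n^{-1}],1)=0$ unless $w=1$.

For (H5), use the associativity of (5.1). For $h\in T(\mathbf Z)$, the line $\mathrm{gr}\,\Delta[h]$ is trivialized by its underlying motive $\mathbf Z$, compatibly with products and conjugation. So on associated gradeds the isomorphisms (5.1) descend to $\Omega$. ∎

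## 6. The equivalence

In this section $G$ is any split reductive group with connected center.

### 6.1. The monodromic equivalence

**Theorem 6.1.** *There is a $\widehat{\mathcal C}$-enriched monoidal equivalence $\mathcal H^c_{\mathrm{aut}}\cong\mathcal H^c_{\mathrm{sp}}$ which is the identity on $R$ and matches the $J_\lambda$.*

*Proof.* If the derived group is simply connected, combine Theorem 3.2 with Propositions 4.6 and 5.3.

In general, choose an extension $G_2\to G$ by a split central torus $D$, with simply connected derived group. The center of $G_2$ is connected. On each side there is a monoidal functor $q\colon\mathcal H_2\to\mathcal H$. It is direct image along $LG_2\to LG$ on the automorphic side, and base change along $\mathcal Z_2\to\mathcal Z$ on the spectral side. It induces the natural map $R_2\to R$.

For $\lambda\in X_*(D)\subset\Omega_2$, take $\nabla_\lambda=J_\lambda$ and fix an isomorphism $z_\lambda\colon qJ_\lambda\cong1$ on each side.

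The proofs of (H4) and (H5), and Lemma 4.5, did not use that roots are primitive. So the images of tilting words generate $\mathcal H^c$, condition (H5) holds for $G$, and $\underline{\mathrm{Hom}}(1,q\nabla_w)=0$ for $w\notin X_*(D)$. The filtrations in the proof of Lemma 3.4 then give
$$\underline{\mathrm{Hom}}(q\Xi,q\Xi')=\bigoplus_{\lambda\in X_*(D)}R\otimes_{R_2}\underline{\mathrm{Hom}}(\Xi,J_\lambda\Xi'),$$
where at most one summand is nonzero. In particular these mapping objects are flat.

Composition and products of the $q\Xi$ are therefore determined by $\mathrm{Tilt}_2$, together with the isomorphisms
$$J_\lambda\Xi_s\cong\Xi_sJ_\lambda,\qquad J_\lambda\nabla_\omega\cong\nabla_\omega J_\lambda,\qquad J_\lambda J_\mu\cong J_{\lambda+\mu}\qquad(\lambda,\mu\in X_*(D))$$
that $q$ sends to the ones induced by the $z_\lambda$. It remains to see that $\Psi$ preserves these.

The first is characterized by its compatibility with $\Xi_s\to1$, so it is preserved. The other two are unique up to sign. Construct $\chi$ for $G_2$ from associative isomorphisms for $G$, and identify $\chi(J_\lambda)$ with $\chi'(J_\lambda)$ by means of the $z_\lambda$. Then these isomorphisms have the same sign on both sides, and Proposition 3.7(2) applies.

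So $\Psi$ descends to the categories of the objects $q\Xi$, and we conclude as in (3.2). ∎

### 6.2. Proof of Theorem 1.1

Let $\mathcal P$ be the category of enriched presheaves on the common category of tilting words. It has colimit-preserving monoidal functors to $\mathcal H_{\mathrm{aut}}$ and $\mathcal H_{\mathrm{sp}}$, which are equivalences on $(-)^c$. Write $\delta$ for the $R$-algebra $\mathbf Z$ in all three categories, as Lemma 5.1 allows. We obtain monoidal functors
$$\widehat{\mathsf H}\cong\mathrm{Bimod}_\delta(\mathcal H_{\mathrm{aut}})\longleftarrow\mathrm{Bimod}_\delta(\mathcal P)\longrightarrow\mathrm{Bimod}_\delta(\mathcal H_{\mathrm{sp}})\cong\mathrm{End}_{\mathcal Z}(\mathcal N).\tag{6.1}$$
The first identification is Proposition 5.2. The last one holds because $\mathcal N$ is the category of $\delta$-modules in $\mathcal M$.

Up to shift and twist, $\delta$ is the free $A$-module. So the objects $\delta\,\Xi$ are atomic generators of $\mathcal H_{\mathrm{aut}}$. In $\mathcal P$ they are atomic, and they generate a subcategory containing every $\delta$-module. Hence the left arrow of (6.1) is an equivalence.

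The right arrow is an equivalence on bimodules whose underlying object lies in $(-)^c$. On the automorphic side these form $\mathsf H^{\mathrm{lc}}$, by Proposition 5.2. On the spectral side they form $\mathrm{Coh}(\mathrm{St}^{\mathrm{mot}})$, because coherence can be tested after direct image along the closed embedding $\mathrm{St}\to\widetilde{\mathrm{St}}$. This gives the upper row of Theorem 1.1.

Applying $\mathrm{gr}$ to (6.1) and repeating the argument gives the lower row, together with the commutativity of the square.

Finally, let $\lambda$ be dominant and let $M$ correspond to $\mathcal O(\lambda)$. Then $\mathfrak aM\mathfrak a^\vee\cong\delta J_\lambda$. So $M$ is the costandard extension, from the stratum of $\lambda$, of an equivariant motive with underlying object $\mathbf Z$. By (M1) the equivariant structure on $\mathbf Z$ is unique. Hence $M\cong\nabla_\lambda^{\mathrm{eq}}$. ∎
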